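\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Ball}{\mathbb{B}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\scriptE}{\mathcal{E}}
\newcommand{\scriptK}{\mathcal{K}}
\newcommand{\scriptN}{\mathcal{N}}
\DeclareMathOperator{\diam}{diam}

\begin{document}
\title[The Stein--Tomas problem for bilinear manifolds]{The Stein--Tomas problem for bilinear manifolds of every dimension and codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this article, we solve the $L^2$ Fourier restriction problem for the graph of an arbitrary bilinear map $\R^m\times\R^n\to\R^k$. Above every rectangle, the $L^2\to L^q$ norm of the extension operator is comparable to the lower bound given by Knapp examples. No curvature hypothesis is made, the endpoint is included, and the constants do not depend on the map. We give three applications to general quadratic manifolds. Knapp examples determine their Strichartz estimates in $L^r_tL^q_x$ for $r\geq 2q$. They determine the Stein--Tomas exponent to within $2$. They determine it exactly for generic manifolds of dimension $d$ and codimension between $d$ and a small multiple of $d^2$.
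\end{abstract}

\maketitle

\section{Introduction}

Work on Fourier restriction in higher codimension, from \cite{Christ, Mockenhaupt} to \cite{CLMP, DMV, GGO}, has taken as its model the graph of a quadratic map $Q:\R^d\to\R^k$. We always assume that the components of $Q$ are linearly independent real quadratic forms. Above the rectangle
$$
R^\ell:=\{\xi\in\R^d:|\xi_j|\leq l_j,\ 1\leq j\leq d\},\qquad \ell=(l_1,\ldots,l_d)\in(0,\infty]^d,
$$
the associated extension operator is
$$
\scriptE^\ell_Qf(t,x):=\int_{R^\ell}e^{i(t\cdot Q(\xi)+x\cdot\xi)}f(\xi)\,d\xi,\qquad (t,x)\in\R^k\times\R^d.
$$
We write $\1:=(1,\ldots,1)$ and omit the superscript when $R^\ell=\R^d$.

When $k=1$, the $L^2\to L^q$ bounds for these operators are those of Stein--Tomas and Strichartz \cite{Strichartz, Tomas}. For larger $k$, Fourier decay no longer predicts the answer, and the sharp range has been known only in special cases. In this article, we approach the problem in the way that Schwend and Stovall \cite{SS} approach degenerate hypersurfaces. We slice the manifold, apply the Hausdorff--Young inequality in the slicing variables, and keep exact account of the dependence on eccentric boxes. The expected answer is expressed in terms of such boxes.

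\begin{definition}\label{D:Knapp}
A \emph{body} is a compact convex set with nonempty interior that is symmetric about the origin. For a body $\Theta\subseteq\R^d$, let
$$
\Omega_Q(\Theta):=\{t\in\R^k:|t\cdot Q(\xi)|\leq1\text{ for all }\xi\in\Theta\}.
$$
The \emph{Knapp constant} of $Q$ above $R^\ell$ is
\begin{equation}\label{E:K}
\scriptK^\ell_{q,r}(Q):=\sup_{\Theta\subseteq R^\ell}|\Theta|^{\frac12-\frac1q}|\Omega_Q(\Theta)|^{\frac1r}.
\end{equation}
The \emph{Knapp exponent} $\kappa(Q)$ is the least $\kappa$ such that $|\Omega_Q(\Theta)|\lesssim_Q|\Theta|^{-\kappa}$ for all bodies $\Theta\subseteq R^\1$.
\end{definition}

The least exponent exists and is rational (Lemma~\ref{L:kappa}). Balls show that $\kappa(Q)\geq\frac{2k}d$, and $Q$ is called \emph{well-curved} if equality holds. The inequality defining $\kappa(Q)$ is a form of Oberlin's affine curvature condition \cite{Oberlin}. Gressman \cite{GressmanOberlin} characterized well-curvedness by means of geometric invariant theory. Whether this necessary condition is also sufficient is the natural question, which we record as a conjecture.

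\begin{conjecture}\label{C:main}
The operator $\scriptE^\1_Q$ maps $L^2$ boundedly into $L^q$ if and only if $q\geq2+2\kappa(Q)$.
\end{conjecture}

Our main result proves the conjecture, in a uniform form, whenever $Q$ is bilinear.

\begin{theorem}\label{T:bilinear}
Let $B:\R^m\times\R^n\to\R^k$ be bilinear, regarded as a quadratic map on $\R^{m+n}$. For $2\leq q\leq r<\infty$ and $\ell\in(0,\infty]^{m+n}$,
\begin{equation}\label{E:bilinear}
\|\scriptE^\ell_B\|_{L^2\to L^r_tL^q_x}\sim\scriptK^\ell_{q,r}(B),
\end{equation}
with implicit constants independent of $B$ and $\ell$. This remains true if the supremum in \eqref{E:K} is taken only over products $\theta\times\theta'$ of ellipsoids $\theta\subseteq\R^m$, $\theta'\subseteq\R^n$.
\end{theorem}

The exponent is often easy to compute. Write $B_l(\xi,\eta)=\sum b_{ijl}\xi_i\eta_j$. We call $B$ \emph{balanced} if, for each of the three indices, the matrices obtained by fixing the value of that index are mutually orthogonal and have equal Hilbert--Schmidt norms.

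\begin{corollary}\label{C:range}
Let $B$ be bilinear and $1<p\leq2$. Then $\scriptE^\1_B$ maps $L^p$ boundedly into $L^q$ if and only if $q\geq(1+\kappa(B))p'$. If $B$ is balanced, then $\kappa(B)=k/\min\{m,n\}$.
\end{corollary}

For example, multiplication of $a\times b$ matrices by $b\times c$ matrices is balanced, and its sharp $L^2$ range is $q\geq2+2\max\{a,c\}/b$. The bracket of a compact simple Lie algebra is balanced, and its sharp range is $q\geq4$, although every form $t\cdot[\xi,\eta]$ is degenerate. The simplest instance is the cross product on $\R^3$, for which Fourier decay gives only $q\geq5$.

We now turn to general quadratic maps. Here we obtain a complete answer in part of the mixed norm range.

\begin{theorem}\label{T:general}
Let $Q$ be any quadratic map, $q\geq2$, and $2q\leq r<\infty$. Then
\begin{equation}\label{E:general}
\|\scriptE^\ell_Q\|_{L^2\to L^r_tL^q_x}\sim\scriptK^\ell_{q,r}(Q),
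\end{equation}
with implicit constants independent of $Q$ and $\ell$. Consequently, $\scriptE^\1_Q$ maps $L^2$ boundedly into $L^s$ for all $s\geq4+2\kappa(Q)$.
\end{theorem}

In particular, when $\frac kr=\frac d2(\frac12-\frac1q)$ and $2q\leq r<\infty$, the scale invariant Strichartz estimate $\scriptE_Q:L^2\to L^r_tL^q_x$ holds if and only if $Q$ is well-curved.

Theorem~\ref{T:general} leaves a gap of $2$ in Conjecture~\ref{C:main}, and we do not close it for every $Q$. We do close it, apart from the endpoint, under a stronger form of well-curvedness.

\begin{theorem}\label{T:generic}
Assume that
\begin{equation}\label{E:strong}
|\Omega_Q(\Theta)|\,(\diam\Omega_Q(\Theta))^k\lesssim_Q|\Theta|^{-\frac{4k}d}\qquad\text{for every body }\Theta.
\end{equation}
Then $Q$ is well-curved, and $\scriptE^\1_Q$ maps $L^2$ boundedly into $L^q$ for all $q>2+\frac{4k}d$. If $d\leq k\leq d^2/1000$, then \eqref{E:strong} holds for every $Q$ outside a proper algebraic subvariety.
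\end{theorem}

We have not tried to optimize the constant $1000$.

We recount the earlier progress known to us. If each nonzero form $t\cdot Q$ has rank at least $\rho$, then Fourier decay gives the range $q\geq2+\frac{4k}\rho$ \cite{BS, Greenleaf}. Christ \cite{Christ} (for $k=2$) and Mockenhaupt \cite{Mockenhaupt} obtained the range $q>2+\frac{4k}d$ under the hypothesis
\begin{equation}\label{E:CM}
\int_{\mathbb S^{k-1}}|\det D^2(t\cdot Q)|^{-\gamma}\,dt<\infty,\qquad 0<\gamma<\tfrac kd.
\end{equation}
For $k=2$, this is equivalent to well-curvedness, by the work of Dendrinos--Musta\c t\u a--Vitturi \cite{DMV}. For $k\geq3$ it is more restrictive. It fails for Lie brackets, and when $k>d$ it fails as soon as the determinant changes sign. Cao--Li--Miao--Pang \cite{CLMP} compare these and other nondegeneracy conditions. Sharp estimates for particular families, often extending beyond $L^2$, appear in \cite{CMP, DV} and the references there. Gan--Guth--Oh \cite{GGO} prove $L^p\to L^p$ estimates for general $Q$. We know of no earlier result that gives the sharp $L^2$ range for all bilinear maps, or that locates it within an absolute constant for all quadratic maps.

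As for the method, the slicing argument is that of \cite[Lemma~4.2]{SS}, where it is credited to Drury--Guo \cite{DG}. There, Hausdorff--Young is followed by a restriction estimate on each slice. Our slices are flat, and what remains after Hausdorff--Young is an average over $m$-planes. A similar reduction is familiar from Lieb's work on ambiguity functions \cite{Lieb}. We estimate the averages with Guth's visibility lemma \cite{Guth}, as developed by Zhang \cite{Zhang} and Gressman \cite{GressmanTesting}. The passage from that lemma to a testing integral is Gressman's. He has also treated such integrals for maximally nondegenerate Radon-like transforms \cite{GressmanLocal}, which is the closest antecedent of the scale invariant case of our estimate for the averages. To handle every $B$, we bound the testing integral by the volume of a subvariety of a Grassmannian (Lemma~\ref{L:ellipsoid}), and we adapt the visibility ellipsoids to the rectangle (Lemma~\ref{L:local}). The proof of Theorem~\ref{T:generic} adds a two-ends argument in the spirit of Wolff \cite{Wolff}.

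Two natural questions remain. Does \eqref{E:general} hold for $q\leq r<2q$? How far does Corollary~\ref{C:range} extend into the region $p>2$?

\subsection*{Notation}
Implicit constants in $\lesssim$ and $\sim$ may depend on the dimensions and the exponents. Further dependence is indicated by a subscript. Ellipsoids are centered at the origin, $\|\cdot\|_E$ is the norm whose unit ball is $E$, and $\Ball^m$ is the Euclidean unit ball of $\R^m$. We write $\|\cdot\|_{\rm HS}$ for the Hilbert--Schmidt norm.

\section{Slicing, visibility, and the geometry of ellipsoids}

In this section we collect four lemmas. Throughout, $2\leq q<\infty$, $B:\R^m\times\R^n\to\R^k$ is bilinear, and $M_t$ is the $n\times m$ matrix defined by
$$
t\cdot B(\xi,\eta)=\eta\cdot M_t\xi.
$$
Points of $\R^m\times\R^n$ are written $z=(\xi,y)$.

\subsection{Slicing}
For a Borel function $H\geq0$ on $\R^{m+n}$, set
$$
\scriptN_t(H):=\Bigl(\int_{\R^n}\Bigl(\int_{\R^m}H(\xi,y+M_t\xi)^{q'}\,d\xi\Bigr)^{q-1}dy\Bigr)^{\frac1q}.
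$$
By Fubini's theorem, changing $H$ on a null set does not change $\scriptN_t(H)$.

\begin{lemma}\label{L:slicing}
Fix $t\in\R^k$.

\emph{(i)} Let $G\in L^2(\R^{m+n})$ vanish for large $|\xi|$, and let $P$ be real and measurable. Then
$$
S(x,y):=\int e^{i(x\cdot\xi+P(\xi))}G(\xi,y+M_t\xi)\,d\xi
$$
obeys $\|S\|_{L^q(\R^{m+n})}\lesssim\scriptN_t(|G|)$.

\emph{(ii)} Let $w$ be positive and Borel on $\{H>0\}$, and assume that $\int(H/w)(\xi,y+M_t\xi)\,d\xi\lesssim1$ for all $y$. Then $\scriptN_t(H)^q\lesssim\int H^2w^{q-2}\,dz$.
\end{lemma}

\begin{proof}
Part (i) is the Hausdorff--Young inequality in $x$, for fixed $y$. For (ii), we write
$$
H^{q'}=(H/w)^{\frac{q-2}{q-1}}(H^2w^{q-2})^{\frac1{q-1}},
$$
apply H\"older's inequality in $\xi$, and integrate in $y$.
\end{proof}

\subsection{Visibility}
The weights $w$ will come from the following known result.

\begin{lemma}[\cite{GressmanTesting, Guth, Zhang}]\label{L:visibility}
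Let $\psi\geq0$ be a Borel function on $\R^N$ with bounded support and $0<\int\psi\leq1$. There exist a Borel set $Z\subseteq\{\psi>0\}$, with $\{\psi>0\}\setminus Z$ null, and a Borel family of ellipsoids $\{E_z\}_{z\in Z}$, with $|E_z|\lesssim\psi(z)^{-1}$, such that
\begin{equation}\label{E:visibility}
\int_{\{u\in\R^j:\,z_0+Lu\in Z\}}\frac{du}{|L^{-1}(E_{z_0+Lu})|}\lesssim1
\end{equation}
for all $z_0\in\R^N$, $1\leq j<N$, and injective linear $L:\R^j\to\R^N$.
\end{lemma}

This is the degree one case of \cite[Lemma~1, \S2.2]{GressmanTesting}, and we indicate the translation. We may normalize $\int\psi=1$. The cited lemma provides a Borel function $\tilde\psi=\psi$ a.e.\ and Borel frames $\omega^z$ of determinant $\pm1$ such that
$$
\int_{\{\pi=0\}}\tilde\psi^{\frac jN}\|d\pi\|_{\omega^z}\,d\mathcal H^j\lesssim1
$$
for every affine $\pi:\R^N\to\R^{N-j}$ whose components have orthonormal gradients. Here $\|d\pi\|_{\omega^z}$ is a constant multiple of the volume of $D\pi(\omega^z\Ball^N)$, and hence of $\mathcal H^j(\omega^z\Ball^N\cap\ker D\pi)^{-1}$. We take $Z:=\{0<\psi=\tilde\psi<\infty\}$ and $E_z:=\psi(z)^{-1/N}\omega^z\Ball^N$.

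For an ellipsoid $E\subseteq\R^{m+n}$, define
\begin{equation}\label{E:h}
h(E,t):=|E|^{-\frac12}\,|\{\xi\in\R^m:(\xi,M_t\xi)\in E\}|.
\end{equation}
If we apply Lemma~\ref{L:visibility} with $\psi=H^2$, then $H(z)\lesssim|E_z|^{-1/2}$ on $Z$. By \eqref{E:visibility} with $L\xi=(\xi,M_t\xi)$, Lemma~\ref{L:slicing}(ii) applies with $w(z)=h(E_z,t)$. Thus
\begin{equation}\label{E:global}
\scriptN_t(H\chi_Y)^q\lesssim\int_YH(z)^2h(E_z,t)^{q-2}\,dz,\qquad\text{for all $t$ and all Borel $Y\subseteq Z$.}
\end{equation}
The important feature is that the ellipsoids do not depend on $t$.

\subsection{From ellipsoids to Knapp examples}
By completing the square, each ellipsoid $E\subseteq\R^{m+n}$ has a unique representation
\begin{equation}\label{E:normal form}
\|(\xi,y)\|_E^2=|A^{-1}\xi|^2+|A'(y-M\xi)|^2,
\end{equation}
with $A$ and $A'$ symmetric and positive definite, and $M$ an $n\times m$ matrix. Set $X_t:=A'(M_t-M)A$ and
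$$
\theta_t:=A(I+X_t^TX_t)^{-\frac12}\Ball^m\subseteq A\Ball^m,\qquad
\theta'_t:=A'(I+X_tX_t^T)^{-\frac12}\Ball^n\subseteq A'\Ball^n.
$$
Let $\Gamma_E(t)$ be the matrix of the orthogonal projection of $\R^{m+n}$ onto the graph of $X_t$.

\begin{lemma}\label{L:ellipsoid}
With implicit constants independent of $E$ and $B$,
\begin{gather}
h(E,t)^2\sim|\theta_t||\theta'_t|,\label{E:h theta}\\
\|D\Gamma_E(t)u\|_{\rm HS}\sim\sup_{\theta_t\times\theta'_t}|u\cdot B|,\qquad u\in\R^k,\label{E:dGamma}\\
\int_{\R^k}|\Omega_B(\theta_t\times\theta'_t)|^{-1}\,dt\lesssim1.\label{E:area}
\end{gather}
\end{lemma}

\begin{proof}
Write $X=X_t$ and $\Delta:=\det(I+X^TX)=\det(I+XX^T)$. We have $|E|\sim\det A/\det A'$, and the set in \eqref{E:h} is exactly $\theta_t$. Hence both sides of \eqref{E:h theta} are comparable to $\Delta^{-1}\det A\det A'$.

The columns of
$$
U:=\begin{pmatrix}I\\X\end{pmatrix}(I+X^TX)^{-\frac12},\qquad V:=\begin{pmatrix}-X^T\\I\end{pmatrix}(I+XX^T)^{-\frac12}
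$$
are orthonormal bases of the graph of $X$ and of its orthogonal complement. Differentiating $\Gamma_E=UU^T$, we find that $D\Gamma_E(t)u=VWU^T+UW^TV^T$, where
$$
W:=(I+XX^T)^{-\frac12}A'M_uA(I+X^TX)^{-\frac12}.
$$
The left side of \eqref{E:dGamma} is therefore $\sqrt2\|W\|_{\rm HS}$, while the right side is the operator norm of $W$.

By \eqref{E:dGamma}, the integrand in \eqref{E:area} is comparable to the Jacobian $\det(D\Gamma_E^TD\Gamma_E)^{1/2}$. By the Cauchy--Binet formula, this is at most $\sum_\gamma|\det D\gamma|$, where $\gamma$ ranges over the $k$-tuples of entries of $\Gamma_E$. Each $\gamma$ is a rational map of degree $O(1)$ from $\R^k$ into $[-1,1]^k$. By B\'ezout's theorem, each point has $O(1)$ preimages at which $\det D\gamma\neq0$. The area formula now gives $\int|\det D\gamma|\lesssim1$.
\end{proof}

\subsection{Symmetrizing}
To a quadratic map $Q$ on $\R^d$ we associate the symmetric bilinear map
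$$
B_Q(\xi,\eta):=Q(\xi+\eta)-Q(\xi)-Q(\eta).
$$

\begin{lemma}\label{L:symmetrizing}
Given ellipsoids $\theta,\theta'\subseteq\R^d$, there is an ellipsoid $\Theta\subseteq\theta+\theta'$ with $|\Theta|^2=|\theta||\theta'|$ and $\Omega_{B_Q}(\theta\times\theta')\subseteq d\,\Omega_Q(\Theta)$.
\end{lemma}

\begin{proof}
After a linear change of variables, $\theta=\Ball^d$ and $\theta'$ has semiaxes $\lambda_ie_i$. Let $\Theta$ have semiaxes $\lambda_i^{1/2}e_i$. The volume identity is clear. Splitting the coordinates according to whether $\lambda_i\leq1$ shows that $\Theta\subseteq\theta+\theta'$. If $t\in\Omega_{B_Q}(\theta\times\theta')$, then by symmetry,
$$
|t\cdot B_Q(e_i,e_j)|\leq\min\{\lambda_i^{-1},\lambda_j^{-1}\}\leq(\lambda_i\lambda_j)^{-\frac12}.
$$
Hence $|t\cdot Q|\leq d$ on $\Theta$.
\end{proof}

\section{Negative results: The Knapp examples}

Let $\Theta\subseteq R^\ell$ be a body and let $\Theta^*$ be its polar, so that $|\Theta^*|\sim|\Theta|^{-1}$. If $2t\in\Omega_Q(\Theta)$ and $2x\in\Theta^*$, then $|t\cdot Q(\xi)+x\cdot\xi|\leq1$ on $\Theta$, and so $|\scriptE^\ell_Q\chi_\Theta(t,x)|\gtrsim|\Theta|$. Therefore
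\begin{equation}\label{E:Knapp}
\|\scriptE^\ell_Q\|_{L^p\to L^r_tL^q_x}\gtrsim|\Theta|^{\frac1{p'}-\frac1q}|\Omega_Q(\Theta)|^{\frac1r}.
\end{equation}
This proves the lower bounds in \eqref{E:bilinear} and \eqref{E:general}. It also shows that $q\geq(1+\kappa(Q))p'$ is necessary for $\scriptE^\1_Q$ to map $L^p$ into $L^q$. It remains to justify the definition of $\kappa(Q)$.

\begin{lemma}\label{L:kappa}
The least exponent $\kappa(Q)$ in Definition~\ref{D:Knapp} exists and is rational.
\end{lemma}

\begin{proof}
By John's theorem, it suffices to consider $\Theta=A\Ball^d$ with $\|A\|\leq1$. Then $|\Omega_Q(\Theta)|\sim D(A)^{-1/2}$, where $D(A)$ is the Gram determinant of the matrices of the forms $Q_l\circ A$. This is a polynomial in $A$, positive on invertible matrices. Thus
$$
\varphi(s):=\max\{D(A)^{-\frac12}:\|A\|\leq1,\ |\det A|\geq s\},\qquad 0<s\leq1,
$$
is positive, monotone, and semialgebraic. By its Puiseux expansion at $0$, $\varphi(s)\sim_Qs^{-\kappa}$ for some rational $\kappa$, and this is the least admissible exponent.
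\end{proof}

\section{Upper bounds for bilinear manifolds: The proof of Theorem~\ref{T:bilinear}}

Let $\scriptK$ denote the supremum in \eqref{E:K}, taken over products of ellipsoids. By \eqref{E:Knapp}, it suffices to show that $\|\scriptE^\ell_Bf\|_{L^r_tL^q_x}\lesssim\scriptK\|f\|_2$ for nonzero $f\in C^\infty_c(R^\ell)$. We may therefore assume that $R^\ell$ is bounded. Since both sides transform in the same way under dilations of the coordinates, we may further assume that $\ell=\1$.

We write the spatial variable as $(x,y)\in\R^m\times\R^n$ and set
$$
G(\xi,y):=\int e^{iy\cdot\eta}f(\xi,\eta)\,d\eta.
$$
Then
$$
\scriptE^\1_Bf(t,x,y)=\int e^{ix\cdot\xi}G(\xi,y+M_t\xi)\,d\xi.
$$
Let $\mathcal C$ be the collection of cubes $\nu+[0,1)^n$, $\nu\in\Z^n$, and define
$$
H(\xi,y):=\sup_{y'\in C}|G(\xi,y')|,\qquad y\in C\in\mathcal C.
$$
The function $G(\xi,\cdot)$ has frequencies in $[-1,1]^n$. Hence Sobolev embedding on each $C$ and Plancherel's theorem give $\|H\|_2\lesssim\|f\|_2$. By Lemma~\ref{L:slicing}(i), it suffices to prove that
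\begin{equation}\label{E:goal}
\|\scriptN_t(H)\|_{L^r_t}\lesssim\scriptK\|H\|_2
\end{equation}
for every Borel $H\geq0$ that vanishes when $\xi\notin[-1,1]^m$ and is constant on each set $\{\xi\}\times C$. By monotone convergence, we may assume that $H$ has bounded support, and we normalize $\|H\|_2=1$.

Inequality \eqref{E:global} does not yet suffice, because the Knapp examples attached to $E_z$ need not lie in the unit cube. The next lemma corrects this.

\begin{lemma}\label{L:local}
There exist a Borel set $Z'$ and a Borel family of ellipsoids $\{E'_z\}_{z\in Z'}$, each obeying $\|A\|\leq1$ and $\|A'\|\lesssim1$ in the representation \eqref{E:normal form}, such that
$$
\scriptN_t(H)^q\lesssim\int_{Z'}H(z)^2h(E'_z,t)^{q-2}\,dz,\qquad t\in\R^k.
$$
\end{lemma}

\begin{proof}
Let $Z$ and $E_z$ be given by Lemma~\ref{L:visibility} with $\psi=H^2$.

We first arrange the bound on $A'$. Applied to lines in the direction $(0,e_j)$, \eqref{E:visibility} states that the integral of $\chi_Z(z)\|(0,e_j)\|_{E_z}$ along each such line is $O(1)$. Hence, for every $\xi$ and every $C\in\mathcal C$,
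$$
\int_C\chi_Z(\xi,y)\sum_{j=1}^n\|(0,e_j)\|_{E_{(\xi,y)}}\,dy\lesssim1.
$$
Let $Z'$ be the set of $z\in Z$ at which the sum is at most a sufficiently large constant. By Chebyshev's inequality, the following holds for almost every $\xi$: if $H\neq0$ on $\{\xi\}\times C$, then at least half of $\{\xi\}\times C$ lies in $Z'$. With $H':=H\chi_{Z'}$, it follows that
$$
H(\xi,y)^{q'}\leq2\int_{[-1,1]^n}H'(\xi,y+u)^{q'}\,du
$$
for almost every $\xi$ and all $y$. Since $q-1\geq1$, Minkowski's inequality yields $\scriptN_t(H)\lesssim\scriptN_t(H')$.

Next we arrange the bound on $A$. For $z\in Z'$, define $E'_z\subseteq E_z$ by
$$
\|(v,v')\|_{E'_z}^2:=\|(v,v')\|_{E_z}^2+|v|^2,\qquad (v,v')\in\R^m\times\R^n.
$$
Represent $E'_z$ as in \eqref{E:normal form}. Its projection to $\R^m$ is $A\Ball^m$, so $\|A\|\leq1$. Moreover $|A'v'|=\|(0,v')\|_{E_z}\lesssim|v'|$, so $\|A'\|\lesssim1$.

It remains to check the hypothesis of Lemma~\ref{L:slicing}(ii) for $H'$ and $w(z)=h(E'_z,t)$. Fix $t$ and $y$, and write $z=(\xi,y+M_t\xi)$. Let $\Sigma_z$ be the matrix of the quadratic form $v\mapsto\|(v,M_tv)\|_{E_z}^2$, and let $\Sigma_z^J$, $J\subseteq\{1,\ldots,m\}$, denote its principal submatrices. Since $H(z)\lesssim|E_z|^{-1/2}\leq|E'_z|^{-1/2}$,
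$$
\frac{H(z)}{h(E'_z,t)}\lesssim\det(I+\Sigma_z)^{\frac12}\leq1+\sum_{J\neq\emptyset}(\det\Sigma_z^J)^{\frac12},\qquad z\in Z'.
$$
Fix $J\neq\emptyset$, freeze the coordinates $\xi_j$ with $j\notin J$, and let $L$ be the restriction of $v\mapsto(v,M_tv)$ to $\R^J$. Then $(\det\Sigma_z^J)^{1/2}\sim|L^{-1}(E_z)|^{-1}$, so \eqref{E:visibility} gives
$$
\int\chi_{Z'}(z)(\det\Sigma_z^J)^{\frac12}\,d\xi_J\lesssim1.
$$
The frozen coordinates range over $[-1,1]$. Integrating in them, we obtain $\int H'(z)/h(E'_z,t)\,d\xi\lesssim1$, as required.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:bilinear}]
Fix $z\in Z'$, and let $\theta_t,\theta'_t$ be associated with $E'_z$. By Lemma~\ref{L:local}, $\theta_t\times c\theta'_t\subseteq R^\1$ for a constant $c>0$. By \eqref{E:h theta} and the definition of $\scriptK$,
$$
h(E'_z,t)^{\frac rq(q-2)}\sim(|\theta_t||\theta'_t|)^{r(\frac12-\frac1q)}\lesssim\scriptK^r\,|\Omega_B(\theta_t\times\theta'_t)|^{-1}.
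$$
Thus \eqref{E:area} gives $\|h(E'_z,t)^{q-2}\|_{L^{r/q}_t}\lesssim\scriptK^q$, uniformly in $z$. Since $r\geq q$, Lemma~\ref{L:local} and Minkowski's inequality imply that
$$
\|\scriptN_t(H)\|_{L^r_t}^q\lesssim\int_{Z'}H(z)^2\|h(E'_z,t)^{q-2}\|_{L^{r/q}_t}\,dz\lesssim\scriptK^q.
$$
This is \eqref{E:goal}.
\end{proof}

\section{Two applications: The proofs of Corollary~\ref{C:range} and Theorem~\ref{T:general}}

\begin{proof}[Proof of Corollary~\ref{C:range}]
Necessity follows from \eqref{E:Knapp}. If $2+2\kappa(B)\leq q<\infty$, then $\scriptK^\1_{q,q}(B)<\infty$, so Theorem~\ref{T:bilinear} gives the case $p=2$. The case $q=\infty$ is trivial, and the remaining cases follow by interpolation with the $L^1\to L^\infty$ bound.

Now let $B$ be balanced. This means that the Gram matrix attached to each index is a multiple of the identity, a property preserved by orthogonal changes of basis in $\R^m$, $\R^n$, and $\R^k$. Let $\theta,\theta'$ be ellipsoids and put $\Omega:=\Omega_B(\theta\times\theta')$. We choose coordinates along the axes of $\theta$, of $\theta'$, and of the John ellipsoid of $\Omega$, and denote the lengths of the semiaxes by $s_i$, $s'_j$, and $r_l$. Then $|b_{ijl}|s_is'_jr_l\leq1$.

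Normalize $\sum b_{ijl}^2=1$. Because $B$ is balanced, all three marginals of the probability distribution $p_{ijl}:=b_{ijl}^2$ are uniform. Hence
$$
|\theta|^{\frac1m}|\theta'|^{\frac1n}|\Omega|^{\frac1k}\sim\prod_{i,j,l}(s_is'_jr_l)^{p_{ijl}}\leq\prod_{i,j,l}p_{ijl}^{-p_{ijl}/2}\leq(mnk)^{\frac12}.
$$
So $|\Omega|\lesssim(|\theta||\theta'|)^{-k/\min\{m,n\}}$ whenever $\theta\times\theta'\subseteq R^\1$. By the last assertion of Theorem~\ref{T:bilinear}, $\kappa(B)\leq k/\min\{m,n\}$. The bodies $\eps\Ball^m\times\Ball^n$ and $\Ball^m\times\eps\Ball^n$ give the reverse inequality.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:general}]
Given $f\in C^\infty_c(R^\ell)$, set
$$
g(\xi,\eta):=f(\eta+\tfrac\xi2)\overline{f(\eta-\tfrac\xi2)}.
$$
Then $\|g\|_2=\|f\|_2^2$, and $g$ is supported in $2R^\ell\times R^\ell$. Since $Q(\eta+\frac\xi2)-Q(\eta-\frac\xi2)=B_Q(\xi,\eta)$,
$$
\scriptE_Qf(t,x_1)\overline{\scriptE_Qf(t,x_2)}=\scriptE_{B_Q}g\bigl(t,\tfrac{x_1+x_2}2,x_1-x_2\bigr).
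$$
As $\frac r2\geq q$, Theorem~\ref{T:bilinear} applies and gives
$$
\|\scriptE_Qf\|_{L^r_tL^q_x}^2=\|\scriptE_{B_Q}g\|_{L^{r/2}_tL^q_{x,y}}\lesssim\|f\|_2^2\sup_{\theta\subseteq2R^\ell,\ \theta'\subseteq R^\ell}(|\theta||\theta'|)^{\frac12-\frac1q}|\Omega_{B_Q}(\theta\times\theta')|^{\frac2r}.
$$
The ellipsoid $\Theta$ of Lemma~\ref{L:symmetrizing} obeys $\frac13\Theta\subseteq R^\ell$, so the supremum is $\lesssim\scriptK^\ell_{q,r}(Q)^2$. Together with \eqref{E:Knapp}, this proves \eqref{E:general}.

If $4+2\kappa(Q)\leq s<\infty$, then $\scriptK^\1_{s/2,s}(Q)<\infty$, so $\scriptE^\1_Q$ maps $L^2$ into $L^s_tL^{s/2}_x$. Bernstein's inequality in $x$ then gives the bound in $L^s_{t,x}$.
\end{proof}

\section{The generic case: The proof of Theorem~\ref{T:generic}}

Since $|\Omega|\lesssim(\diam\Omega)^k$, condition \eqref{E:strong} implies that $Q$ is well-curved. The rest of the theorem is contained in the three lemmas of this section. We fix $q:=2+\frac{4k}d$ and use the notation of Section~2 with $B=B_Q$.

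In the proof of Theorem~\ref{T:general}, we paired $f$ with itself. Now we pair it with a fixed bump function. This controls each wave packet of $f$ outside of $O(1)$ small cubes of times, and those cubes are handled by induction.

For $\Lambda>0$, let $\mathcal A(\Lambda)$ be the best constant in
$$
\|\scriptE_Qf\|_{L^q([0,1]^k\times\R^d)}\leq\mathcal A(\Lambda)\|f\|_2,
$$
for $f$ supported in an axis-parallel cube of side $\Lambda$. By Hausdorff--Young, $\mathcal A(\Lambda)\lesssim\Lambda^{d(\frac12-\frac1q)}$. By parabolic rescaling and our choice of $q$, the best constant becomes $\mathcal A(\Lambda/K)$ if $[0,1]^k$ is replaced by a translate of $[0,K^{-2}]^k$, for any $K>0$.

\begin{lemma}\label{L:eps}
If \eqref{E:strong} holds, then $\mathcal A(\Lambda)\lesssim_{Q,\eps}\Lambda^\eps$ for all $\Lambda\geq1$ and $\eps>0$.
\end{lemma}

\begin{proof}
We will show that for integers $K\geq2$ and $\Lambda\geq1$,
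\begin{equation}\label{E:recursion}
\mathcal A(\Lambda)\leq C_{Q,K}+C\mathcal A(\Lambda/K),
\end{equation}
with $C$ independent of $K$. The lemma follows by iteration, once $K^\eps>C$.

Fix a real $\phi\in C^\infty_c([-1,1]^d)$ with $\|\phi\|_2=1$. For $G(\xi,y)=\int e^{iy\cdot\eta}g(\xi,\eta)\,d\eta$ in $L^2(\R^{2d})$, define
$$
\Pi G(\zeta):=\int g(\zeta-\eta,\eta)\phi(\eta)\,d\eta.
$$
Then $\|\Pi G\|_2\lesssim\|G\|_2$. If $g(\xi,\eta)=f(\xi+\eta)\phi(\eta)$, then $\Pi G=f$ and $\|G\|_2\sim\|f\|_2$. After truncating in $y$ and passing to the limit, it therefore suffices to bound $\scriptE_Q\Pi G$ when $G$ has bounded support, $\|G\|_2=1$, and $G(\xi,y)=0$ unless $\xi$ lies in a given cube of side $\Lambda+2$. For such $G$ and any Borel set $Y$, the function $\Pi(G\chi_Y)$ is supported in $O(1)$ cubes of side $\Lambda$.

For $t\in[0,1]^k$, write $e^{it\cdot Q(\eta)}\phi(\eta)=\int e^{iu\cdot\eta}\Phi_t(u)\,du$, and note that $\|\Phi_t\|_{q'}\lesssim_Q1$. Expanding $Q(\xi+\eta)$, we find that
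$$
\scriptE_Q\Pi G(t,x)=\int\Phi_t(y-x)\int e^{i(x\cdot\xi+t\cdot Q(\xi))}G(\xi,y+M_t\xi)\,d\xi\,dy.
$$
The same identity holds for $G\chi_Y$. Let $Z$ and $E_z$ be given by Lemma~\ref{L:visibility} with $\psi=|G|^2$. By H\"older's inequality in $y$, Lemma~\ref{L:slicing}(i), and \eqref{E:global},
\begin{equation}\label{E:fixed time}
\|\scriptE_Q\Pi(G\chi_Y)(t,\cdot)\|_q^q\lesssim_Q\int_Y|G(z)|^2h(E_z,t)^{q-2}\,dz,\qquad t\in[0,1]^k,\ Y\subseteq Z.
\end{equation}

For $z\in Z$, we define the set of exceptional times
$$
T_z:=\{t\in[0,1]^k:\|D\Gamma_{E_z}(t)u\|_{\rm HS}\geq K^2|u|\text{ for all }u\in\R^k\}.
$$
We will use two of its properties.

First, let $t\in[0,1]^k\setminus T_z$. By \eqref{E:dGamma}, $\Omega_B(\theta_t\times\theta'_t)$ has diameter $\gtrsim K^{-2}$. Apply Lemma~\ref{L:symmetrizing} to $\theta_t,\theta'_t$. By \eqref{E:h theta}, the resulting ellipsoid obeys $|\Theta|\sim h(E_z,t)$. Thus \eqref{E:strong} gives $h(E_z,t)^{q-2}\lesssim_QK^{2k}|\Omega_B(\theta_t\times\theta'_t)|^{-1}$, and by \eqref{E:area},
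\begin{equation}\label{E:far}
\int_{[0,1]^k\setminus T_z}h(E_z,t)^{q-2}\,dt\lesssim_QK^{2k}.
\end{equation}

Second, $T_z$ has $O(1)$ connected components, each of diameter $O(K^{-2})$. Indeed, $\Gamma_{E_z}$ is a smooth embedding, because $t\mapsto M_t$ is injective. The set $\Gamma_{E_z}(T_z)$ is semialgebraic, of complexity $O(1)$ independent of $K$ and $z$, and it lies in a ball of radius $O(1)$. Such a set has $O(1)$ components, and any two points of a component are joined within it by a piecewise smooth curve of length $O(1)$ \cite[Chapter~4]{YC}. By the definition of $T_z$, the preimage of this curve has length $O(K^{-2})$.

Now tile $[0,1]^k$ by closed cubes $I$ of side $K^{-2}$, and set $Y_I:=\{z\in Z:T_z\cap I\neq\emptyset\}$. By the second property, $\sum_I\chi_{Y_I}\lesssim1$. On $I\times\R^d$, we split $G=G\chi_{Y_I}+G\chi_{Z\setminus Y_I}$. By \eqref{E:fixed time} and \eqref{E:far},
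$$
\sum_I\|\scriptE_Q\Pi(G\chi_{Z\setminus Y_I})\|_{L^q(I\times\R^d)}^q\lesssim_Q\int_Z|G(z)|^2\int_{[0,1]^k\setminus T_z}h(E_z,t)^{q-2}\,dt\,dz\lesssim_QK^{2k}.
$$
By rescaling, and since $q\geq2$,
$$
\sum_I\|\scriptE_Q\Pi(G\chi_{Y_I})\|_{L^q(I\times\R^d)}^q\lesssim\mathcal A(\Lambda/K)^q\sum_I\|G\chi_{Y_I}\|_2^q\lesssim\mathcal A(\Lambda/K)^q.
$$
These two estimates prove \eqref{E:recursion}.
\end{proof}

\begin{lemma}
If \eqref{E:strong} holds, then $\scriptE^\1_Q$ maps $L^2$ boundedly into $L^s$ for all $s>q$.
\end{lemma}

\begin{proof}
We use Tomas's argument \cite{Tomas}. Fix $\chi\in C^\infty_c(\R^d)$ with $\chi\geq\chi_{R^\1}$. It suffices to show that convolution with $\scriptE_Q\chi$ maps $L^{s'}$ into $L^s$. Using a smooth dyadic partition of unity in $t$, write $\scriptE_Q\chi=\sum_{j\geq0}F_j$, where $|t|\lesssim1$ on the support of $F_0$ and $|t|\sim2^j$ on that of $F_j$, $j\geq1$. Since $\|M_t\|\gtrsim_Q|t|$, van der Corput's lemma gives $\|F_j\|_\infty\lesssim_Q2^{-j/2}$.

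Next, $\|F_j*u\|_q\lesssim_{Q,\eps}2^{j\eps}\|u\|_{q'}$ for all $\eps>0$. To see this, we may localize both time variables to one cube of side $O(2^j)$. Writing the dyadic cutoff as an integral of characters with $L^1$ norm $O(1)$ then reduces matters to the rescaled form of Lemma~\ref{L:eps} and its dual.

We interpolate these two bounds, take $\eps$ small, and sum in $j$.
\end{proof}

\begin{lemma}
If $d\leq k\leq d^2/1000$, then \eqref{E:strong} holds for every $Q$ outside a proper algebraic subvariety.
\end{lemma}

\begin{proof}
Call a triple $(j,v,w)$, $v\leq w$, \emph{good} for $Q$ if $t\cdot B_Q(\xi,\eta)$ does not vanish identically on $T\times V\times W$, for any subspaces $T\subseteq\R^k$ and $V\subseteq W\subseteq\R^d$ of dimensions $j,v,w$. For fixed $T,V,W$, vanishing imposes $j(vw-\frac{v(v-1)}2)$ independent linear conditions on $Q$. The choices of $T,V,W$ form a compact variety of dimension $j(k-j)+w(d-w)+v(w-v)$. Hence $(j,v,w)$ is good for all $Q$ outside a proper subvariety, provided that
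\begin{equation}\label{E:count}
j\bigl(vw-\tfrac{v(v-1)}2-(k-j)\bigr)>w(d-w)+v(w-v).
\end{equation}

Our hypothesis forces $d\geq1000$. Set $J:=2\lfloor d/8\rfloor$ and $b:=\lceil4k/d\rceil$, so that $b\leq5k/d\leq d/200$. We claim that the following triples are generically good:
\begin{gather}
(1,v,w),\qquad v+w=d+J+1;\label{E:triples 1}\\
(j_v,v,J+1-v),\qquad 1\leq v\leq J/2,\quad j_v:=k-vb+1.\label{E:triples 2}
\end{gather}

If a form vanishes on $V\times W$, with $v+w=d+J+1$, then its kernel has dimension at least $J+1$. So for \eqref{E:triples 1} it suffices that $(1,J+1,d)$ be good. For that triple, \eqref{E:count} reads $\frac12(J+1)(J+2)>k-1$, which holds because $J>\frac d4-2$.

For \eqref{E:triples 2}, put $w:=J+1-v$. The right side of \eqref{E:count} is at most $w(d-w+v)\leq wd$, and the left side exceeds $j_vv(w-\frac{v-1}2-b)$. We have $w>d/8$, hence $b<w/25$, and $j_v>k(1-5v/d)\geq3d/8$. If $v\geq6$, the left side thus exceeds $\frac{3d}8\cdot6\cdot0.46w>wd$. If $v\leq5$, then $w\geq0.244d$, $j_v\geq0.975d$, and $w-2-b\geq0.95w$. The left side then exceeds $0.92wd$, while the right side is less than $0.77wd$. This proves the claim.

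Fix $Q$ for which all of these triples are good. In proving \eqref{E:strong}, we may assume that $\Theta$ is an ellipsoid, with semiaxes of lengths $s_1\geq\cdots\geq s_d$. Let $r_1\geq\cdots\geq r_k$ be the corresponding lengths for the John ellipsoid of $\Omega_Q(\Theta)$. Since \eqref{E:strong} is invariant under dilation of $\Theta$, we may assume that $r_1=1$.

If $(j,v,w)$ is good, then by compactness the norm of the trilinear form $t\cdot B_Q(\xi,\eta)$ on $T\times V\times W$ is bounded below, uniformly in $T,V,W$. By polarization, this form is $O(1)$ on $\Omega_Q(\Theta)\times\Theta\times\Theta$. Taking $T,V,W$ to be spanned by the longest axes, we conclude that $r_js_vs_w\lesssim_Q1$.

The triples \eqref{E:triples 1} now give $\prod_{i>J}s_i\lesssim_Q1$, and the triples \eqref{E:triples 2} give $\prod_{i\leq J}s_i\lesssim_Q\prod_vr_{j_v}^{-1}$. The blocks $\{j_v,\ldots,j_v+b-1\}$ are disjoint, $r_l\leq r_{j_v}$ on the $v$-th block, and every $r_l$ is at most $1$. Therefore
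$$
|\Theta|^{\frac{4k}d}\lesssim_Q\prod_{v=1}^{J/2}r_{j_v}^{-b}\leq\prod_{l=1}^kr_l^{-1}\sim|\Omega_Q(\Theta)|^{-1},
$$
which is \eqref{E:strong}.
\end{proof}

\end{document}
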